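\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Eb}{\mathsf E_b}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\en}{\mathfrak e}
\newcommand{\sm}{\mathsf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1}}

\title{The Large Deviation Principle for the KMP Process in Every Dimension}
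\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the dynamical large deviation principle for the Kipnis--Marchioro--Presutti process on the discrete torus, started in equilibrium, in every dimension and with an explicit good rate function. In $d=1$ the rate function is the action predicted by Bertini, Gabrielli and Lebowitz. In $d\ge2$ energy can be moved into a condensate, and the action must be relaxed by an entropy defect. Keeping the condensate is free in $d\ge3$. In $d=2$ it costs exactly $4$ per unit time, a lattice constant which the macroscopic action does not see.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction \& Main Results}

In the Kipnis--Marchioro--Presutti (KMP) process \cite{KMP}, neighbouring sites repeatedly pool their energies and split the total uniformly at random. On the diffusive scale the energy follows the heat equation. Bertini, Gabrielli and Lebowitz \cite{BGL} derived formally the cost of departing from it: a solution of the skeleton equation
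\begin{equation}\tag{Sk$_g$}\label{sk}
\partial_tu=\tfrac12\Delta u-\nabla\cdot(ug)
\end{equation}
should cost $\frac12\|g\|_{L^2_{t,x}}^2$. The mobility is $u^2$, and the equilibrium measures lack the exponential moments that the standard method \cite{KOV,KL} would need.

Heydecker \cite{H} proved the lower bound for smooth positive paths. He also showed that finite cost is compatible with passing through a point mass ($d=1$) and with infinitely many jumps ($d=2$), and that for $d\ge3$ every path bounded below by a positive constant has finite cost. That work leaves the upper bound open and does not identify the costs. We know of no earlier matching bounds in any dimension. Here we determine the cost of every path, for all $d\geq 1$.

\subsection{The KMP Process \& Its Rate Function}
Let $\TT^d_N=(N^{-1}\Z/\Z)^d$. A \emph{bond} is a pair $b=(x,y)$ with $y=x+e_i/N$. The \emph{rings} are the points $(t,b,p)\in[0,T]\times\{\text{bonds}\}\times[0,1]$ of a Poisson process of intensity $N^2dt\,dp$. At a ring, $(\xi(x),\xi(y))$ becomes $(ps_b,(1-p)s_b)$, where $s_b=\xi(x)+\xi(y)$. Under $\PP$, the $\xi_0(x)$ are independent exponential variables of mean $\rho>0$, independent of the rings. We study
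\[
\pi^N=N^{-d}\sum_x\xi_t(x)\,dt\,\delta_x
\]
in the path space $\cX$ of \cite{H}. This consists of the nonnegative measures $\Xi$ on $[0,T]\times\TT^d$ whose time marginal is $\en\,dt$ for a constant $\en=\en(\Xi)$, with the weak topology. Unmarked norms are those of $L^2_{t,x}$, and $w$ always denotes $\log u$.

If $\xi_0$ is a measure of mass $\en$ whose absolutely continuous part has density $u_0$, put $S_\rho(\xi_0)=\en/\rho-1-\int\log(u_0/\rho)$. In \textbf{dimension $d=1$}, define
\begin{equation}\label{I1}
I(\Xi)=S_\rho(\xi_0)+\tfrac12\inf\{\|g\|^2:\xi\text{ solves \eqref{sk} weakly}\}
\end{equation}
if $\Xi=u\,dt\,dx=\xi_t(dx)\,dt$, with $u\in L^2_{t,x}$, $w\in L^1_{t,x}$, $\nabla w\in L^2_{t,x}$ and $\xi$ weakly continuous. Otherwise $I(\Xi)=\infty$.

In \textbf{dimension $d\ge2$} we need the defect of the skeleton equation in logarithmic form. For $w\in L^1_{t,x}$ with $\nabla w\in L^2_{t,x}$, and for $g\in L^2_{t,x}$, this is the distribution
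\begin{equation}\label{nu}
\nu=\partial_tw-\tfrac12\Delta w-\tfrac12|\nabla w|^2+\nabla\cdot g+g\cdot\nabla w
\end{equation}
on $(0,T)\times\TT^d$. For smooth $u$, this says that $\partial_tu=\frac12\Delta u-\nabla\cdot(ug)+u\nu$. If $\nu$ is a finite signed measure, then $t\mapsto\int w_t$ has bounded variation, and so has a limit $\int w_{0+}$ at $0$. Let
\[
\cA(u)=\inf_g\Big\{-\int w_{0+}+\tfrac12\|g\|^2+\|\nu^-\|_{\rm TV}\Big\},
\]
where $\nu^-$ is the negative part and $g$ ranges over the fields for which $\nu$ is a finite measure. We put $\cA(u)=\infty$ if there are none, or if $w$ lacks the stated regularity. Finally,
\begin{equation}\label{I2}
I(\Xi)=\frac\en\rho+\log\rho-1+\inf_{u\,dt\,dx\le\Xi}\Big\{\cA(u)+\kappa_d\,\Big|\Big\{t:\int u_t<\en\Big\}\Big|\Big\},
\end{equation}
where
\[
\kappa_2=4,\qquad\kappa_d=0\quad(d\ge3).
\]
We call $u$ the \emph{bulk} and $\Xi-u$ the \emph{condensate}. Removing energy $dE$ from the bulk at a point where its density is $u$ costs $dE/u$. Returning it is free.

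\subsection{Statement of Results}

\begin{theorem}[Large deviation principle]\label{main}
Let $d\ge1$ and $\rho,T>0$. The function $I$ has compact sublevel sets, and for every closed $\mathcal F\subset\cX$ and open $\mathcal U\subset\cX$,
\begin{align*}
\limsup_NN^{-d}\log\PP(\pi^N\in\mathcal F)&\le-\inf_{\mathcal F}I,\\
\liminf_NN^{-d}\log\PP(\pi^N\in\mathcal U)&\ge-\inf_{\mathcal U}I.
\end{align*}
\end{theorem}

In particular, paths of finite cost cannot jump in $d=1$. To compare with \cite{H} in higher dimensions, let $\mathcal I_\rho$ be the right-hand side of \eqref{I1} on smooth positive paths, and $\infty$ elsewhere.

\begin{corollary}\label{cor}
Let $d\ge2$.
\begin{enumerate}[label=(\roman*)]
\item If $\Xi\ge\gamma\,dt\,dx$ with $\gamma>0$, then $I(\Xi)\le\en/\rho-\log(\gamma/\rho)-1+\kappa_dT$. Equality holds if $\Xi-\gamma\,dt\,dx$ is nonzero and singular.
\item There are smooth positive paths with $I<\mathcal I_\rho$.
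\item For $d=2$, $I$ is not the lower semicontinuous envelope of $\mathcal I_\rho$.
\end{enumerate}
\end{corollary}

Part (i) extends \cite[Theorem 2(iii)]{H} to $d=2$, with an optimal constant. By (ii), the bound of \cite[Theorem 1]{H} is not sharp for $d\ge2$. By (iii), the two-dimensional rate function cannot be reached by approximating with smooth paths, which is the method of \cite[Section 4]{H}.

\subsection{An Overview of the Proof}
The KMP dynamics are linear, and their adjoint is an averaging process $h$ which runs backwards in time. The upper bound starts from the identity
\begin{equation}\label{magic}
\int_0^1\frac{h(x)h(y)}{(ph(x)+(1-p)h(y))^2}\,dp=1,
\end{equation}
which makes $\prod_xh(x)^{-1}$ a martingale. By Jensen's inequality it can be localised to $\prod_xh(x)^{-a(t,x)}$ with $0\le a\le1$, and this constraint is dual to the term $\|\nu^-\|_{\rm TV}$. We reset $h$ at random times so that it tracks $a/u$. No moments of $\xi$ beyond the first are needed.

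Silencing the $2d$ bonds around a site costs $2dN^2$ per unit time. This is negligible at speed $N^d$ for $d\ge3$, of the right order for $d=2$, and prohibitive for $d=1$. For $d=2$ we show that a condensate occupies boundedly many sites, so that nothing cheaper is possible. For $d=1$, a Hardy inequality shows that moving a point mass in zero time has a logarithmically divergent cost.

\subsection{Organisation of the Paper}
Section~\ref{prelim} collects basic tools. Sections~\ref{bulk} and~\ref{two} prove the upper bound for $d\ge2$, and Section~\ref{lower} proves the lower bound. Section~\ref{one} treats $d=1$.

\subsection{Literature Review \& Discussion}

\subsubsection{The KMP Process}
The action \eqref{I1} comes from \cite{BGL}; see also \cite{PRV} for the static cost and the associated gradient flow. From \cite{H} we take the path space, the logarithmic entropy estimate, the role of the Moser--Trudinger inequality, and the idea of carrying energy in spikes. Our quadratic identities are relatives of \cite[Lemma 3.15]{H}. The proofs below do not rely on the theorems of that paper.

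The process $h$ is a random average process \cite{FF}. It appears as the hidden temperature in \cite{DFG}, and the description of KMP by a walk in a random environment is used in \cite{BC}. Logarithmic costs for fast one-dimensional pulses were found within macroscopic fluctuation theory in \cite{MS,SMS}. Large deviations on a fixed lattice, in a large spin limit, are studied in \cite{GS}.

\subsubsection{Defect Terms in Rate Functions}
A cost given by one sign of an entropy defect is familiar from the Jensen--Varadhan functional \cite{V}. A formal action which misses paths of finite cost also occurs for Kac's process \cite{HK,BBBC}. The skeleton equation viewpoint follows \cite{FG}, and the use of forward and backward martingales in Section~\ref{one} goes back to \cite{LZ}. We do not treat boundary reservoirs or deterministic initial data.

\section{Preliminaries}\label{prelim}

\subsection{Walkers and Duality}
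Write $\ip{f,f'}=N^{-d}\sum_xf(x)f'(x)$, $\en_N=\ip{1,\xi}$ and $\nabla_bf=f(y)-f(x)$. Lattice functions are extended as step functions. Let $\Eb$ denote the average over the outcome of one ring on $b$. The energy sent from $x$ to $y$ in that ring is $J_b=(1-p)\xi(x)-p\xi(y)$.

A \emph{walker} on an endpoint of a ringing bond goes to $x$ with probability $p$, and otherwise to $y$. Given the rings, a walker started from a law proportional to $\xi_0$ has law proportional to $\xi_t$ at time $t$. Averaged over the rings, it is a simple random walk.

The \emph{dual process} $h$ is read backwards in time: a ring replaces both $h(x)$ and $h(y)$ by $ph(x)+(1-p)h(y)$. Thus $h_s(v)$ is the mean of $h_t$ at the position of a walker started from $(s,v)$, and $\ip{h_t,\xi_t}$ is constant in $t$.

\subsection{Entropy Inequalities}
We often use $\E_\QQ Y\le\Ent(\QQ|\PP)+\log\E_\PP e^Y$. For a predictable $f(t,b,p)$ which is bounded given $\xi_0$, it applies to
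\begin{equation}\label{mart}
Y=\sum_{\rm rings}f-N^2\int_0^T\sum_b\int_0^1(e^f-1)\,dp\,dt,\qquad\E_\PP e^Y=1 .
\end{equation}
The same holds with the rings read backwards. We call the subtracted term the compensator.

\begin{lemma}\label{FK}
If $V_b(t,\xi)$ satisfies $|V_b|\le\frac12$ and $\Eb V_b=0$, then
\[
N^2\,\E_\QQ\int_0^T\sum_b(V_b-3\Eb V_b^2)\,dt\le\Ent(\QQ|\PP).
\]
\end{lemma}
\begin{proof}
For a ring taking $\xi$ to $\xi'$, use \eqref{mart} with
\begin{equation}\label{fV}
f=\log\frac{1-V_b(\xi)}{1-V_b(\xi')},\qquad\int_0^1(e^f-1)\,dp\le-V_b+3\Eb V_b^2 .
\end{equation}
Time reversal preserves $\PP$ and changes the sign of $\sum f$. By Cauchy--Schwarz, $\E_\PP\exp(N^2\int\sum_b(V_b-3\Eb V_b^2))\le1$.
\end{proof}

\subsection{Reduction to Local Bounds}
Define
\[
I^+(\Xi)=-\inf_{\mathcal U\ni\Xi}\limsup_NN^{-d}\log\PP(\pi^N\in\mathcal U),
\]
and define $I^-$ with $\liminf$ in place of $\limsup$. Both are lower semicontinuous, and $I^+\le I^-$. The sets $\{\en\le M\}$ are compact, so $\pi^N$ is exponentially tight by Cram\'er's theorem. Theorem~\ref{main} therefore follows from
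\[
I\le I^+\quad\text{(upper bound)},\qquad I^-\le I\quad\text{(lower bound)}.
\]
We also recall that $I^-(\Xi)\le\limsup N^{-d}\Ent(\QQ^N|\PP)$ whenever $\pi^N\to\Xi$ in $\QQ^N$-probability.

\section{The Upper Bound for the Bulk}\label{bulk}

In this section $d\ge1$. Fix $\Xi$ with $c:=I^+(\Xi)<\infty$.

\subsection{The Bulk Density}
For $K\in\mathbb N$, let $\pi^{N,K}$ be the space-time empirical measure of $\xi^{\le K}=\xi1(\xi\le K)$. For bounded $\en_N$, the family $(\pi^N,(\pi^{N,K})_K)$ lies in a compact metrisable space. Covering the fibre above $\Xi$ by finitely many small neighbourhoods gives a subsequence, functions $u^K\le K$, and events $\Omega_N$ such that
\[
\PP(\Omega_N)\ge e^{-N^d(c+o(1))},\qquad\pi^N\to\Xi,\quad\pi^{N,K}\to u^K\ \text{ uniformly on }\Omega_N.
\]
Put $\QQ=\PP(\,\cdot\,|\Omega_N)$, so that $\Ent(\QQ|\PP)\le N^d(c+o(1))$. The $u^K$ increase to a function $u\le\Xi$. We pass to further subsequences without comment.

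For continuous $\phi\ge0$ we have $\E_\PP e^{-\phi\xi_t^{\le K}(x)}\le(1+\rho\phi)^{-1}+e^{-K/\rho}$. Apply the entropy inequality at each time, integrate, and let $N\to\infty$ and then $K\to\infty$. This gives $\iint\{\log(1+\rho\phi)-\phi u\}\le cT$. Letting $\phi$ approximate $1/(u+\eps)$, and then $\eps\downarrow0$, shows that $w\in L^1_{t,x}$.

\begin{proposition}\label{ub}
We have $\nabla w\in L^2_{t,x}$ and $c\ge\en/\rho+\log\rho-1+\cA(u)$.
\end{proposition}

For $d\ge3$, this is the upper bound.

\subsection{The Dual Process with Resets}
Fix $\lambda\ge1$, $K\ge2$ and $\eta\in(0,1)$. Fix also a continuous function $\phi(t,x)$ and a constant $h_T$, both with values in $[\eta,1/\eta]$. Let $\cT$ be an independent Poisson process of rate $\lambda$. Run the dual process from $h_T$, resetting it at each $t\in\cT$ to
\[
\phi^A_t=\phi_t1_{A_t^c}+\eta1_{A_t}.
\]
At such a time, $h_t$ denotes the value arriving from later times.

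Extend $\QQ$ to $\hat\QQ$ by taking $A_t=\{\xi_t>K\}$. Extend $\PP$ to $\hat\PP$ by taking for $A_t$ independent Bernoulli sets of density $1/K$. Since $|A_t|\le\en_NN^d/K$ under $\hat\QQ$, each reset adds at most $N^d(\en_N\log K+2)/K$ to the entropy. Hence
\[
\Ent(\hat\QQ|\hat\PP)\le N^d(c+\eps_K+o(1)),
\]
where $\eps_K$ denotes any quantity which vanishes as $K\to\infty$ with the other parameters fixed. Under $\hat\PP$, $h$ is independent of $\xi_0$. Below, $\E$ is the expectation under $\hat\QQ$. Note that $\E\sum_{t\in\cT}F_t=\lambda\E\int F_t\,dt$ if $F_t$ depends only on $\xi$, the rings and the resets after $t$.

Write $z=\log h$ and $\delta_b=\nabla_bz$, and let $\mathsf R(\delta_b,p)$ be the integrand in \eqref{magic}. Then $\mathsf R=1+(2p-1)\delta+O(\delta^2)$ and $\int\mathsf R\,dp=1$. So, for $0\le a\le1$,
\begin{equation}\label{Gamma}
0\le\Gamma_a(\delta):=1-\int_0^1\mathsf R^a\,dp=\tfrac16a(1-a)\delta^2+O(|\delta|^3),
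\end{equation}
and $\Gamma_{1/2}(\delta)>0$ for $\delta\ne0$.

Let $a(t,x)$ be smooth with values in $[0,1]$, and let $a_b$ be its mean over the endpoints of $b$. A ring multiplies $\prod_xh(x)^{-a(x)}$ by $e^f=e^{\delta_b\nabla_ba/2}\mathsf R^{a_b}$. Call the corresponding backward variable \eqref{mart} $Y_a$. Telescoping gives
\begin{equation}\label{Y}
\begin{split}
\frac{Y_a}{N^d}={}&\ip{a_T,z_T}-\ip{a_0,z_0}+\sum_{t\in\cT}\ip{a_t,\log\phi_t^A-z_t}-\int\ip{\partial_ta,z}\,dt\\
&+N^{2-d}\int\sum_b\Big\{\Gamma_{a_b}(\delta_b)-\tfrac12\delta_b\nabla_ba+O(\delta_b^2/N)\Big\}\,dt .
\end{split}
\end{equation}
Let $\bar z$ and $\bar h$ be weak-$*$ limits of $\E z$ and $\E h$. Then $\bar h\ge e^{\bar z}$.

\begin{lemma}\label{dual}
With $\cE_t=N^{2-d}\sum_b\delta_b^2$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\E\int\cE_t\,dt$ is bounded in $N$, and hence $\nabla\bar z\in L^2_{t,x}$.
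\item $\E\int\ip{h_t,\xi_t^{\le K}}\,dt\to\iint\bar hu^K$.
\item $\liminf_N\E\int N^{2-d}\sum_b\Gamma_{a_b}(\delta_b)\,dt\ge\frac12\iint a(1-a)|\nabla\bar z|^2$. This remains true if a bounded number of randomly chosen bonds is omitted at each time.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take $a=\frac12$ in \eqref{Y}, and use that $z$ is bounded.

(ii) Let $F(x)$ be smooth. A ring changes $\sum_xFh$ by $O(|\delta_b|)$, with mean $-\frac12\nabla_bF\nabla_bh$. Take a partition $(t_j)$ into at most $N+1$ intervals, and multiply these increments by a sign on each interval. The compensator in \eqref{mart} is at most $C_FN^d\int(1+\cE_t)\,dt$. Summing $e^Y$ over all choices of signs and using the entropy inequality gives
\[
\E\sum_j|\ip{F,h_{t_{j+1}}-h_{t_j}}|\le C_F.
\]
Averaging over shifts of a regular partition, $\E\int|\ip{F,h_{t+s}-h_t}|\,dt\le C_Fs$ for $s\ge T/N$. Together with (i), this shows that $h$ is approximated in $L^1(\hat\QQ\otimes dt\,dx)$ by its space-time mollifications, uniformly for large $N$. The mollifications lie in compact sets of continuous functions, on which $\pi^{N,K}\to u^K$ uniformly. Since $\xi^{\le K}\le K$, (ii) follows.

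(iii) Sample $(t,x)$ uniformly and put $Z(k)=Nz_t(x+k/N)$ for $k\in\Z^d$, considered modulo constants. By (i), $(t,x,Z)$ converges in law along a subsequence. In the limit, conditionally on $(t,x)$, the gradient of $Z$ is translation invariant and square integrable, with mean $\nabla\bar z(t,x)$.

Let $F$ be a bounded continuous local function of this gradient, and let $\varphi$ be smooth. Apply \eqref{mart} to the increments of $\pm N^{-1}\sum_x\varphi(t,x)F(Z)$. By telescoping, their sum has mean $O(N^{d-1})$. The compensator is $\pm N^{d+1}\int\ip{\varphi,\mathsf L^NF}\,dt+O(N^d)$. Here $\mathsf L^NF$ is bounded and converges locally uniformly to $\mathsf LF$, where $\mathsf L$ is the generator of the unit-rate dual process on $\Z^d$. Thus $\E[\mathsf LF\,|\,t,x]=0$ in the limit. By truncation and dominated convergence, this extends to nonnegative quadratic $F$.

Let a tilde denote the average over a cube of side $\ell$, and take $F=\widetilde{Z^2}-\tilde Z^2$. Direct computation gives
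\begin{align*}
\mathsf L(Z(k)^2)&=\tfrac12\Delta(Z^2)(k)-\tfrac16\sum_{k'\sim k}(Z(k')-Z(k))^2,\\
\mathsf L(\tilde Z(k)^2)&=\tfrac12\Delta(\tilde Z^2)(k)-\tfrac12\sum_{k'\sim k}(\tilde Z(k')-\tilde Z(k))^2+q,
\end{align*}
where $0\le q\le C\ell^{-2d}\sum(\nabla_bZ)^2$, summed over the bonds meeting the cube. Taking conditional expectations,
\[
\big(\tfrac13+C\ell^{-d}\big)\E[|\nabla Z|^2\,|\,t,x]\ge\E[|\nabla\tilde Z|^2\,|\,t,x]\ge|\nabla\bar z|^2 .
\]
Let $\ell\to\infty$, and conclude by \eqref{Gamma} and Fatou's lemma. The omitted bonds are sampled with vanishing probability, so they do not affect this argument.
\end{proof}

\subsection{Proof of Proposition \ref{ub}}\leavevmode

\step{1. Passage to the Limit.} Let $\eps\le a\le1$, with $a_0=1$ and $a_T=h_T=\eps>0$. Given $h$, the variable $\prod_x\rho h_0(x)e^{(1/\rho-h_0(x))\xi_0(x)}$ has $\hat\PP$-mean one. Multiply $e^{Y_a}$ by it, so that the terms in $z_0$ cancel. On $A_t$ we have $\phi^A_t=\eta\le h_t$. Hence duality gives, under $\hat\QQ$,
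\[
\ip{h_0,\xi_0}=\eps\en_N+\sum_{t\in\cT}\ip{\phi_t^A-h_t,\xi_t}\le\eps\en_N+\sum_{t\in\cT}\ip{\phi_t-h_t,\xi_t^{\le K}}.
\]
Put $B_\eps=\en/\rho+\log\rho+\eps\log\eps-\eps\en$ and
\[
\Psi(z)=\iint\Big\{-z\big(\partial_ta-\tfrac12\Delta a\big)+\tfrac12a(1-a)|\nabla z|^2\Big\}.
\]
The entropy inequality, \eqref{Y} and Lemma~\ref{dual} yield
\begin{equation}\label{key}
c+\eps_K\ge B_\eps+\lambda\iint\big\{a(\log\phi-\bar z)+(e^{\bar z}-\phi)u\big\}+\Psi(\bar z).
\end{equation}
We could replace $u^K$ by $u$ here because the bounds on $\bar z$ do not depend on $K$.

\step{2. Frequent Resets.} Bound the right side of \eqref{key} below by its infimum over all bounded $\bar z$ with $\nabla\bar z\in L^2_{t,x}$. Then let $K\to\infty$, and let $\phi$ approximate $a/u$. With $z^*=\log a-w\in L^1_{t,x}$, we obtain
\[
c\ge B_\eps+\inf_z\Big\{\lambda\iint a\big(e^{z-z^*}-1-(z-z^*)\big)+\Psi(z)\Big\}.
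\]
As $\lambda\to\infty$, near-minimisers converge to $z^*$ in $L^1_{t,x}$, because $\Psi(z)\ge-C\|z\|_{L^1}$. By lower semicontinuity,
\begin{equation}\label{key2}
c\ge B_\eps+\Psi(z^*).
\end{equation}
Take $a=a(t)$ nonincreasing and equal to $\frac12$ on $[\tau,T]$. Since $\int w_t\le\log\en$, \eqref{key2} bounds $\int_\tau^T\!\int|\nabla w|^2$ uniformly in $\tau$. So $\nabla w\in L^2_{t,x}$.

\step{3. Identification of the Defect.} Define
\[
\Phi(a,g)=\iint\Big\{w\,\partial_ta-\tfrac12\nabla a\cdot\nabla w+\tfrac12a|\nabla w|^2+g\cdot(\nabla a-a\nabla w)+\tfrac12|g|^2\Big\}.
\]
Expanding the square in $\Psi$ gives $\Psi(z^*)=\min_g\Phi(a,g)-\eps\log\eps+\eps-1$. Let $a$ be smooth with $0\le a\le1$, $a_0=1$ and $a_T=0$. Apply \eqref{key2} to $\eps+(1-\eps)a$ and let $\eps\to0$, to get
\[
\min_g\Phi(a,g)\le c':=c-\en/\rho-\log\rho+1 .
\]
The function $\Phi$ is affine in $a$, and convex in $g$ with weakly compact sublevel sets. By the minimax theorem, a single $g$ satisfies $\Phi(a,g)\le c'$ for all these $a$.

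For $f\in C_c^\infty((0,T)\times\TT^d)$ we have $\Phi(a+f,g)=\Phi(a,g)-\nu(f)$, with $\nu$ as in \eqref{nu}. First take $|f|\le\frac12$, and $a=a(t)$ nonincreasing and equal to $\frac12$ on the support of $f$. Then $\Phi(a,g)$ is bounded below independently of $f$, so $\nu$ is a finite measure. Next take $0\le f\le1$, and let $a(t)$ fall from $1$ to $0$ during $[0,\tau]$. As $\tau\to0$ we find $-\int w_{0+}+\frac12\|g\|^2-\nu(f)\le c'$. The supremum over $f$ gives $\cA(u)\le c'$.\qed

\section{The Cost of a Condensate in Dimension $d=2$}\label{two}

We keep the setting of Section~\ref{bulk}, with $d=2$, and put $\cC=\{t:\int u_t<\en\}$. We shall improve Proposition~\ref{ub} by $4|\cC|$.

\subsection{Localisation of the Condensate}
We first rule out fast oscillations of the bulk energy.

\begin{lemma}\label{mass}
With $m^K_t=\ip{1,\xi_t^{\le K}}$, we have
\[
\lim_{K\to\infty}\limsup_N\E\int\Big(m_t^K-\int u_t\Big)^+dt=0.
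\]
\end{lemma}
\begin{proof}
Take $\phi=h_T=1$, $\eta=1/\lambda$ and $a=\frac12$, so that $z\le0$. Then \eqref{Y} gives
\[
\iint(1-\bar h)\le-\iint\bar z\le2(c+\eps_K)/\lambda.
\]
If $\tau$ is the first reset after $t$, duality gives $\ip{h_t,\xi_t}\le m^K_\tau+\en_N/\lambda$. Averaging over the resets,
\[
m_t^K\le\int_t^T\lambda e^{-\lambda(s-t)}m_s^K\,ds+\en_N\big(e^{-\lambda(T-t)}+\lambda^{-1}\big)+\E\big[\ip{1-h_t,\xi_t^{\le K}}\,\big|\,\xi\big].
\]
The first term converges to the same average of $\int u_s^K\le\int u_s$. By Lemma~\ref{dual}(ii), the integrated mean of the last term converges to at most $\iint(1-\bar h)u$. Let $K\to\infty$ and then $\lambda\to\infty$, using $u\in L^1_{t,x}$.
\end{proof}

Let $n_t(r)$ be the number of sites with $\xi_t(x)>r$.

\begin{lemma}\label{levels}
For $k\ge2$ and $n\ge\max(1,N^2e^{-8k})$,
\[
\int_0^T\QQ(n_t(e^k)\ge n)\,dt\le C(k^{-1/2}+n^{-1/2}).
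\]
\end{lemma}
\begin{proof}
Put
\[
\chi(s)=\min(1,se^{-k})^{18},\quad\alpha(x)=\frac{\chi(\xi(x))}{n+\sum_{x'}\chi(\xi(x'))},\quad v=\min(k,\log^+\xi).
\]
If $n_t(e^k)\ge n$, then $\sum\alpha\ge\frac12$, and the sites with $\xi\le e^{k/2}$ contribute at most $e^{-k}$ to this sum. So $\sum\alpha v\ge k/8$ on this event.

Let $\mathsf G$ be the mean-zero Green function of the unscaled torus Laplacian. Its gradient is at most $C/(1+r)$ at lattice distance $r$. With $\theta_b=\nabla_b(\mathsf G*\alpha)$, and since $\ip{1,v}\le\en_N$,
\[
\sum\alpha v\le\en_N+\sum_b\theta_b\nabla_bv .
\]
Split the kernel $\nabla\mathsf G$ at distance $\sqrt n$, and use $\alpha\le1/n$, $\sum\alpha\le1$ and Young's inequality. This gives
\[
|\theta_b|\le Cn^{-1/2},\qquad\sum_b\theta_b^2\le C\log(2+N^2/n)\le Ck.
\]

Let $\theta_b^\circ$ be $\theta_b$ computed with both endpoints of $b$ emptied, and put $\gamma_b=\chi(s_b)/(n+\sum_{x'\notin b}\chi(\xi(x')))$. Neither quantity changes in a ring on $b$. Emptying the endpoints changes $\alpha$ by at most $2(\alpha(x)+\alpha(y))$ in $\ell^1$. Since $\chi(2s)\le C\chi(s)$, this is comparable to $\gamma_b$. Thus $|\theta_b-\theta^\circ_b|\le C_0\gamma_b$, $\gamma_b\le1/n$ and $\sum\gamma_b\le C$.

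We also have $\Eb\nabla_bv=0$ and $\Eb|\nabla_bv|^2\le\int\log^2\frac p{1-p}\,dp$. Therefore
\[
U_b=\theta_b^\circ\nabla_bv+C_0\gamma_b\big(|\nabla_bv|-\Eb|\nabla_bv|\big)
\]
satisfies
\[
\Eb U_b=0,\quad|U_b|\le Ckn^{-1/2},\quad\sum_b\Eb U_b^2\le Ck,\quad\sum\alpha v\le C+\sum_bU_b.
\]
Apply Lemma~\ref{FK} to a small multiple of $U_b/(k^{1/2}+kn^{-1/2})$. It gives $\E\int\sum\alpha v\,dt\le C(k^{1/2}+kn^{-1/2})$, and we divide by $k/8$.
\end{proof}

Apply Lemma~\ref{levels} with $n=N^2e^{-4k}$ for all dyadic $k\in[k_0,\frac14\log N]$. Outside a set of $\QQ\otimes dt$-measure $Ck_0^{-1/2}+o(1)$, the sites with $e^{k_0}<\xi\le N^{1/4}$ carry energy at most $\sum_ke^{2k}N^2e^{-4k}\le Ce^{-2k_0}N^2$. Apply the lemma also with $k=\frac14\log N$ and $n=R$. Combining these estimates with Lemma~\ref{mass}, for every $\delta>0$ we find $R$ and $\eps>0$ such that, for large $N$,
\begin{equation}\label{loc}
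\int_\cC\QQ(\max\xi_t<\eps N^2)\,dt+\int_0^T\QQ(n_t(N^{1/4})>R)\,dt\le\delta .
\end{equation}

\subsection{Silent Bonds}
For $\cS\subset[0,T]\times\{\text{bonds}\}$, write $|\cS|$ for its total duration, summed over bonds.

\begin{lemma}\label{trap}
For every $\delta>0$ there is, on an extension of $\QQ$, a random set $\cS$ with the following properties. It contains no ring, and at most four bonds at each time. Its law is discrete, with Shannon entropy $o(N^2)$. Finally, $\E|\cS|\ge4(|\cC|-2\delta)-o(1)$.
\end{lemma}
\begin{proof}
Let $L=\lfloor(\log N)^{1/3}\rfloor$. Divide time into blocks, each made of $L$ slots of length $L/N^2$. Add $n_0$ conditionally independent walkers, started from the law proportional to $\xi_0$. This does not change the relative entropy.

Call a block $[s,t]$ \emph{good} if some walker is at a site with $\xi_s\ge\eps N^2$ at time $s$, and $n_t(N^{1/4})\le R$. Choose $n_0$ large and average \eqref{loc} over shifts of the grid. For some shift, the good blocks have expected total length at least $|\cC|-2\delta-o(1)$.

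For each block, let $W$ be the sum of $-\log\min(p,1-p)$ over its rings which have an endpoint within lattice distance $R$ of a walker's position at time $s$. Since $\int\min(p,1-p)^{-1/2}dp<\infty$, \eqref{mart} gives $\E\sum_{\rm blocks}W\le CN^2$. The blocks with $W>\log N$ therefore have expected total length $O(L^2/\log N)=o(1)$.

Consider a good block with $W\le\log N$. Let $S_r$ be the set of sites which can be reached by time $r$, along rings in time order, from the site with $\xi_s\ge\eps N^2$. This set is connected and increasing. If $|S_t|>R$, its first $R+1$ sites lie within distance $R$ of the starting site. By induction over the rings, each of them has energy at least $\eps N^2e^{-W}>N^{1/4}$ at time $t$, which is a contradiction. So $|S_t|\le R$, and $S_r$ is constant during at least $L-R$ slots. In these slots none of its boundary bonds rings, and there are at least four of them.

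In each slot, let $\cS$ consist of four bonds which do not ring and lie within distance $R+1$ of a walker's position at the start of the block, if such bonds exist. The bound on $\E|\cS|$ follows.

The set $\cS$ is determined by the walkers' positions at the $O(N^2/L^2)$ block times, together with one symbol per slot from a fixed finite alphabet. By the entropy inequality, each walker makes $O(N^2)$ jumps on average. A $\Z^2$-valued variable of mean norm $r$ has entropy at most $C\log(2+r)$. By concavity, $\cS$ has entropy $O(\log N+N^2L^{-2}\log L+N^2/L)=o(N^2)$.
\end{proof}

\begin{proof}[Proof of the upper bound for $d=2$]
Add $\cS$ to $\hat\QQ$. Under $\hat\PP$, give $\cS$ the same law, independently of everything else. The relative entropy increases by a mutual information, which is $o(N^2)$ by Lemma~\ref{trap}.

Let $Y_a'$ be $Y_a$ with $\cS$ omitted from the compensator. Given $\cS$, $\xi_0$ and the resets, the variable
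\[
e^{Y_a'}\,e^{N^2|\cS|}\,1(\text{no ring in }\cS)
\]
has $\hat\PP$-mean one. Under $\hat\QQ$, the indicator equals one. Use this variable in place of $e^{Y_a}$ in Step~1 of the proof of Proposition~\ref{ub}. Lemma~\ref{dual}(iii) permits the omission, and the omitted terms $\delta_b\nabla_ba$ contribute $O(1/N)$ to \eqref{Y}. Letting $\delta\to0$, we obtain \eqref{key} with $c-4|\cC|$ in place of $c$. Steps 2 and 3 are unchanged.
\end{proof}

\section{The Lower Bound}\label{lower}

We construct laws for the rings on successive time intervals. They are independent of each other and of $\xi_0$, so their entropies add. To \emph{freeze} a site is to delete all rings on its bonds. Freezing for a time $\tau$ increases the relative entropy by at most $2dN^2\tau$, since taking the marginal on the other bonds cannot increase it.

\subsection{Imposing a Drift}

\begin{lemma}\label{drift}
Let $d\ge1$, let $g$ be smooth on $[0,\tau]\times\TT^d$, and let $\gamma>1$. There are laws for the rings on $[0,\tau]$, of entropy at most $N^d(\frac\gamma2\|g\|^2+o(1))$, with the following property. If the initial empirical measures converge in probability to a deterministic $\mu$, then at each time the empirical measures converge in probability to the solution of \eqref{sk} started from $\mu$.

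If $d\ge2$ and $\mu$ has no atom at $x$, this remains true when a site $x^N\to x$ is frozen.
\end{lemma}
\begin{proof}
\textbf{Step 1. The Mobility.} Consider the unit-rate dynamics on $\Z^d$. Let $k_r(v,v')$ be the transition kernel of a walker, given the rings. The difference of two conditionally independent walkers $X,X'$ is an irreducible Markov chain, which is a simple random walk outside the unit ball. It is therefore not positive recurrent. So $\PP(|X_r-X'_r|\le1)\to0$ for each starting point. By the strong Markov property, the expected fraction of $[0,L]$ spent at distance at most $1$ tends to zero as $L\to\infty$, uniformly in the starting points.

Let $\zeta$ be the KMP process started from the constant $1$. Let $\xi$ use the same rings and start in equilibrium with mean $1$. For two walkers started together,
\[
\E(\xi_r(0)-\zeta_r(0))^2=\E\sum_vk_r(v,0)^2=\PP(X_r=X_r')\to0.
\]
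Hence $\E\int J_b(\zeta_r)^2dp\to\frac13(2+2-1)=1$. Let $J^K_b$ be $J_b$ truncated to $[-K,K]$. We can choose $L$, and then $K$, such that
\[
\sigma:=\frac1L\int_0^L\E\int_0^1J_b(\zeta_r)J_b^K(\zeta_r)\,dp\,dr\ge1/\gamma .
\]

\step{2. The Tilt.} On the torus, restart $\zeta$ from $1$ at each multiple of $L/N^2$. On $b=(x,x+e_i/N)$, give the rings the intensity
\[
N^2\Big(1+\frac{g_i(t,x)}{\sigma N}J_b^K(\zeta_{t-})\Big).
\]
In a space-time window of bounded microscopic size, given the past, these rings can be coupled to untilted ones with failure probability $O(1/N)$. The intensities are at most $2N^2$. So, except with uniformly small probability, the motion of a walker during a block and the nearby values of $\zeta$ depend only on such a window. Bounded local observables in a block therefore have the same limiting conditional means as for the untilted dynamics on $\Z^d$. As $(J^K)^2\le JJ^K$, the entropy is at most $N^d(\|g\|^2/(2\sigma)+o(1))$.

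\step{3. Convergence of Walkers.} Up to $o(1)$, the drift of a walker in direction $i$ is
\[
\frac{g_i(t,X)}\sigma\int_0^1\big[(1-p)J^K_{(X,X+e_i/N)}-pJ^K_{(X-e_i/N,X)}\big]\,dp .
\]
On $\Z^d$, translation invariance gives $\E F(\zeta_r(X_r+\cdot))=\E[\zeta_r(0)F(\zeta_r)]$. So the integral above has untilted mean $\E\int[(1-p)\zeta_r(0)-p\zeta_r(e_i)]J^K_{(0,e_i)}dp$, whose block average is $\sigma$. Given the past, the mean drift over a block is thus $g(t,X)+o(1)$. The deviations from this mean are martingale differences, whose sum vanishes in $L^2$.

The quadratic variation of the walker converges to $t\,\mathrm{Id}$. The cross variation of two walkers is bounded by a multiple of the time they spend at distance at most $1/N$. This time vanishes in mean, by Step~1 and the coupling on windows of arbitrary fixed size. Two walkers therefore converge to independent solutions of $dX=g\,dt+dB$. This identifies the first two moments of $\ip{f,\xi_t}$ for continuous $f$, and proves the first claim.

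Freezing affects only those walkers which come within distance $1/N$ of $x^N$. For $d\ge2$, points are polar for the limiting diffusion, so these walkers have vanishing probability.
\end{proof}

\subsection{Exchanging Energy with the Condensate}
From now on in this section, $d\ge2$. We say that random configurations \emph{converge to $(u,\sm,x)$} if there are sites $x^N\to x$ such that $N^{-d}\xi(x^N)\to\sm$ and the empirical measure of the other sites converges to $u$, both in probability.

\begin{lemma}\label{jump}
Let $u,u'$ be smooth and positive, with $\int u+\sm=\int u'+\sm'$, and let $x,x'\in\TT^d$. Configurations converging to $(u,\sm,x)$ can be taken to configurations converging to $(u',\sm',x')$ in time $o(1)$, with entropy at most $N^d(\int\log^+(u/u')+o(1))$.
\end{lemma}
\begin{proof}
\textbf{Step 1. Prescribed Moves.} Prescribe a sequence of $n\le N^d$ bonds, with marks $p\in[0,1]$. Consider the event that, during a time $N^{-3}$, exactly these rings occur, in order and with marks correct to within $N^{-d-1}$. It has probability $\exp(-O(N^{d-1}+n\log N))$. On this event the outcome is the prescribed one, up to $O(\en_N/N)$ in total variation of the empirical measure. So any $o(N^d/\log N)$ prescribed moves can be made with entropy $o(N^d)$.

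\step{2. Concentration on a Sparse Set.} Put $\vartheta=\max(1,u/u')$ and $M=(\log N)^2$. Take a grid of lattice lines through $x^N$, with spacing of order $N^{1/10}$ lattice steps. Enlarge it in each cell to a connected set $B$, in such a way that the cell averages of $\theta_0=1+(M-1)1_B$ converge uniformly to $\vartheta$. Then $|B|=O(N^d/M)$.

Run the dual process from $1/\theta_0$ for a time $L/N^2$, where $L\in[\sqrt N,2\sqrt N]$ is chosen below. Write $\theta_r=1/h$ after backward time $r/N^2$. By \eqref{magic}, we may tilt the rings by the density $\prod_{\rm rings}\mathsf R=\prod_v\theta_L(v)/\theta_0(v)$. This leaves the law of the ring times unchanged. Moreover $\mathsf R$ is the Jacobian which makes $(ph(x)+(1-p)h(y))^{-1}$ uniform between $1/h(x)$ and $1/h(y)$. So under the tilt, $\theta$ is an ordinary dual process.

It follows that $\E\theta_L$ is the lattice heat flow of $\theta_0$. Since $MN^{1/10}/\sqrt L\to0$, it converges uniformly to $\vartheta$. The entropy of the tilt is at most
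\[
\sum_v\log\E\theta_L(v)=N^d\Big(\int\log\vartheta+o(1)\Big).
\]
Let $\mathcal D(r)=\E\sum_b(\nabla_b\theta_r)^2$. Then $\frac d{dr}\E\sum\theta_r^2=-\frac13\mathcal D(r)$, so $\int_0^\infty\mathcal D\le3M^2N^d$. Duhamel's formula gives
\[
\sum_v\operatorname{Var}\theta_L(v)\le C\int_0^L(1+L-r)^{-d/2}\mathcal D(r)\,dr .
\]
Averaging over $L$, we may choose it so that this sum is at most $N^{d-1/3}$.

Precede this stage by untilted rings for a time $1/\log N$. Then the part of the configuration which did not start at $x^N$ has mean at most $C(\log N)^{d/2}$ at every site, and it is independent of $\theta_L$. When pairing it with $1/\theta_L$, we may therefore replace $\theta_L$ by $\vartheta$.

Now $1/\theta_L(v)$ is within $1/M$ of the probability that the walker from $v$ ends outside $B$. Walkers move a distance $o(1)$ in both stages; in the second, this holds because the ring times are untilted and $L=o(N)$. So the energy which ends outside $B$ converges to $u/\vartheta=\min(u,u')$. Freezing $x^N$ during both stages costs $o(N^d)$, and affects only $o(1)$ of this energy.

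\step{3. Collection and Release.} By Step~1, we may sweep all the energy in $B$ to $x^N$ along a spanning tree. The resulting heap has limiting mass $\sm+\int(u-u')^+=\sm'+\int(u'-u)^+$. Carry it to $x'$ along a self-avoiding path of $O(N)$ steps, leaving portions at finitely many points. The path picks up energy $o(1)$, since $\min(u,u')$ is absolutely continuous. The portions can approximate $(u'-u)^+dx$ arbitrarily well, and a diagonal argument completes the proof.
\end{proof}

\subsection{Regular Paths}

\begin{lemma}\label{regular}
Let $u>0$ and $g$ be smooth, let $u\le\Xi$, and put $\sm(t)=\en-\int u_t$. Then
\begin{equation}\label{cost}
I^-(\Xi)\le\frac\en\rho+\log\rho-1-\int w_0+\tfrac12\|g\|^2+\|\nu^-\|_{\rm TV}+\kappa_d|\{\sm>0\}| .
\end{equation}
\end{lemma}
\begin{proof}
Take a grid $(t_i)$ of mesh $\tau$. By averaging over shifts, we may assume that the intervals with $\sm(t_i)>0$ have total length at most $|\{\sm>0\}|+\tau$. Choose points $x_i$ such that $\sum_i\sm(t_i)1_{[t_i,t_{i+1})}dt\,\delta_{x_i}\to\Xi-u$ as $\tau\to0$. By the law of large numbers, independent samples from $\Xi-u$ on each time slab will do.

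Start from independent exponentials with means $u_0(\cdot)$, and add $\sm(0)N^d$ at a site near $x_0$. The entropy is $N^d(\en/\rho+\log\rho-1-\int w_0+o(1))$.

On $[t_i,t_{i+1}]$ use Lemma~\ref{drift}, freezing the site near $x_i$ if $\sm(t_i)>0$. The freezing accounts for the last term of \eqref{cost}. The bulk arrives at $u_{t_{i+1}}\exp(-\tau\nu(t_i,\cdot)+O(\tau^2))$. In the last $o(1)$ of the interval, use Lemma~\ref{jump} to reach $(u_{t_{i+1}},\sm(t_{i+1}),x_{i+1})$. This costs $\tau\int\nu^-(t_i,\cdot)+O(\tau^2)$. The limiting paths converge to $\Xi$ as $\tau\to0$. Let $\gamma\to1$ and use the lower semicontinuity of $I^-$.
\end{proof}

\subsection{Approximation by Regular Paths}
We use Trudinger's inequality \cite{Mo}: there are constants $\alpha,C>0$ such that $\int_{\TT^2}\exp(\alpha f^2)\le C$ whenever $\int f=0$ and $\|\nabla f\|_{L^2}\le1$. Splitting a function into a smooth part and a small part shows that $e^{qf^2}$ is integrable for every $f\in H^1(\TT^2)$ and every $q$.

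\begin{proof}[Proof of the lower bound for $d\ge2$]
Fix $u\le\Xi$ and $g$ of finite cost in \eqref{I2}. Write $\Xi-u=\sm(t)\,dt\,\bar\xi_t(dx)$, with probability measures $\bar\xi_t$. We construct smooth pairs $(\tilde u,\tilde g)$ and functions $\tilde\sm\geq0$, with $\int\tilde u_t+\tilde\sm(t)$ constant, such that $\tilde u\to u$ and $\tilde\sm\to\sm$ in $L^1$, and the limiting cost does not increase. Lemma~\ref{regular}, applied to $\tilde u+\tilde\sm\,dt\,\bar\xi_t$, and lower semicontinuity then finish the proof.

\step{1. Mollification of the Logarithm.} With $v=g-\frac12\nabla w$, we have $\nu=\partial_tw+\nabla\cdot v+v\cdot\nabla w$. Let $w^\eps$ and $v^\eps$ be space-time mollifications of $w$ and $(1-2\eps/T)v$, evaluated at time $\eps+(1-2\eps/T)t$. Put $g^\eps=v^\eps+\frac12\nabla w^\eps$.

Then $v^\eps\to v$ and $\nabla w^\eps\to\nabla w$ in $L^2_{t,x}$, and $\int w_0^\eps\to\int w_{0+}$. The defect $\nu^\eps$ differs from the rescaled mollification of $\nu$ by a commutator which vanishes in $L^1_{t,x}$. So $\limsup\|(\nu^\eps)^\pm\|_{\rm TV}\le\|\nu^\pm\|_{\rm TV}$. By Jensen's inequality, $U=e^{w^\eps}$ is at most the mollification of $u$. Hence $\int U_t\le\en$ and $U\to u$ in $L^1_{t,x}$. For $d\ge3$, take $\tilde u=U$, $\tilde g=g^\eps$ and $\tilde\sm=\en-\int U_t$.

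\step{2. A Buffer in Dimension Two.} For $d=2$, the small amount of energy lost in Step~1 must not be sent to the condensate. We store it on top of a high, narrow hill instead.

Let $\Theta$ be smooth, concave and nondecreasing, with $\Theta(s)=s$ on $[0,1]$ and $\Theta$ constant on $[2,\infty)$. Fix $\beta>0$. For a large integer $k$, put
\[
K=e^k,\qquad r=e^{-k^2/\beta},\qquad\Theta_K(s)=K\Theta(s/K).
\]
Smoothing a logarithmic profile between the radii $r$ and $\sqrt r$ gives $\psi\ge0$ such that $\beta e^\psi=K$ on the ball $B_r$, $\int|\nabla\psi|^2\le C\beta$, and $\int e^\psi\to1$ as $k\to\infty$. Let $\varrho$ be a smooth probability density supported in $B_r$, with $|\nabla\varrho|\le Cr^{-3}$. With $\mu(t)=\en-\int\Theta_K(U_t)\ge0$, define
\[
\tilde u=\Theta_K(U)+\beta e^\psi+r^2\Theta(\mu/r^2)\varrho,\qquad\tilde\sm=\mu-r^2\Theta(\mu/r^2).
\]
The total energy is constant, and $\tilde\sm=0$ whenever $\mu\le r^2$. Put $\theta=U\Theta_K'(U)/\tilde u\in[0,1]$ and $\tilde g=\theta v^\eps+\frac12\nabla\log\tilde u$. Since $\tilde u\ge K$ on $B_r$,
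\[
\|\tilde g-\theta g^\eps\|\le C\sqrt\beta+C/K,\qquad-\int\log\tilde u_0\le-\int w_0^\eps+\en/K.
\]
Let $\varsigma=U\Theta_K'(U)\nu^\eps+U^2\Theta_K''(U)\,v^\eps\cdot\nabla w^\eps$. Then $\mu'=-\int\varsigma$, and the new defect satisfies $\tilde u\tilde\nu=\varsigma+\Theta'(\mu/r^2)\mu'\varrho$. Hence
\[
\|\tilde\nu^-\|_{\rm TV}\le\|(\nu^\eps)^-\|_{\rm TV}+C\iint\frac UK1(U\le2K)\big(|\nu^\eps|+|v^\eps||\nabla w^\eps|\big).
\]
The last terms have a bounded sum over $k$, uniformly in $\eps$. So for each $n$, some $k\in[n,2n]$ makes the last term at most $C/n$ along a sequence $\eps\to0$. Along that sequence,
\[
\limsup|\{\tilde\sm>0\}|\le|\{\sm>0\}|+\Big|\Big\{t:\int u_t1(w_t>k)\ge e^{-2k^2/\beta}\Big\}\Big| .
\]
For almost every $t$ we have $w_t\in H^1(\TT^2)$, so $\int u_t1(w_t>k)=O(e^{-qk^2})$ for every $q$. The last term therefore vanishes as $k\to\infty$. We conclude by letting $\eps\to0$, then $n\to\infty$, then $\beta\to0$.
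\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (i), take $u=\gamma$ and $g=0$. In the singular case, every $u\le\Xi$ satisfies $u\le\gamma<\en$, which gives equality.

For (ii), take $u=1+\frac12\chi(t/\tau)\cos2\pi x_1$, where $\chi$ rises smoothly from $0$ to $1$ on $[0,1]$ and is then constant. The choice $g=0$ bounds $I$ uniformly in $\tau$. Testing \eqref{sk} against $\cos2\pi x_1$ shows that $\mathcal I_\rho\to\infty$ as $\tau\to0$.

For (iii), differentiating $S_\rho(u_t)$ along a smooth solution of \eqref{sk} gives $\frac14\|\nabla w\|^2\le S_\rho(u_0)+\|g\|^2$. By Trudinger's inequality, a sequence with bounded $\mathcal I_\rho$ is bounded in $L^2_x$ outside sets of times of small measure. It is thus uniformly integrable, and its limits are absolutely continuous. But $I(dt\,(dx+\delta_0))<\infty$ by (i).
\end{proof}

\section{Dimension $d=1$}\label{one}

For the upper bound we return to the setting of Section~\ref{bulk}. We already know that $w\in L^1_{t,x}$ and $\nabla w\in L^2_{t,x}$.

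\subsection{A Hardy Inequality}
For $\ell\in(0,1]$, put
\[
A^\pm(x)=\ell+\frac1N\sum_{k\ge0}e^{-k/(N\ell)}\xi(x\pm k/N).
\]
For $b=(x,y)$, let $A_b^-=\Eb A^-(y)$ and $A_b^+=\Eb A^+(x)$, and define
\[
\cH^\pm_\ell=\frac1N\sum_b\big(s_b/A_b^\pm\big)^2,\qquad\cH_\ell=\cH_\ell^++\cH_\ell^-.
\]

\begin{lemma}\label{hardy}
For each sign and large $N$, there are $V_b$ as in Lemma~\ref{FK}, with $|V_b|\le C_\ell s_b/N$, such that
\[
N\sum_b(V_b-3\Eb V_b^2)\ge c_0\cH^\pm_\ell-C_\ell\en_N .
\]
Here $c_0>0$ is an absolute constant.
\end{lemma}
\begin{proof}
By symmetry, take $A=A^-$. We have $A(y)-A(x)\ge\xi(y)/N-A(x)/(N\ell)$, and both $A(x)$ and $s_b/N$ are at most $2A(y)$. Summation by parts gives
\[
\sum_b\frac{\nabla_b\xi}{A(y)}=\sum_b\xi(x)\Big(\frac1{A(x)}-\frac1{A(y)}\Big)\ge\sum_b\frac{\xi(x)\xi(y)}{2NA(y)^2}-\frac{\en_N}{\ell^2}.
\]
Also $A(y)/A_b=1+O(1/(N\ell))$. So
\[
U_b=\frac{\nabla_b\xi}{NA_b}-\frac{\xi(x)\xi(y)}{4N^2A_b^2}
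\]
satisfies $N\sum_bU_b\ge-C_\ell\en_N$. Moreover $\Eb U_b=-\frac1{24}(s_b/(NA_b))^2$ and $|U_b|\le Cs_b/(NA_b)\le C$. Take $V_b$ to be a small multiple of $U_b-\Eb U_b$.
\end{proof}

Lemmas~\ref{FK} and~\ref{hardy}, with $\ell=1$, give
\begin{equation}\label{L2}
\E\int\ip{\xi_t,\xi_t}\,dt\le C .
\end{equation}
Hence $\Xi=u\,dt\,dx$, with $u\in L^2_{t,x}$.

\subsection{Absolute Continuity in Time}

\begin{proposition}\label{AC}
There is a weakly continuous path $\xi^*$ with $\Xi=\xi_t^*(dx)\,dt$, such that $t\mapsto\int F\,d\xi_t^*$ is absolutely continuous for every smooth $F$. The empirical measures converge to $\xi_t^*$ uniformly in $t$, in $\QQ$-probability.
\end{proposition}
\begin{proof}
Let $m_t:\mathbb R\to\mathbb R$ be the \emph{height function}. It is constant on each bond and jumps by $\xi_t(x)/(N\en_N)$ at each site $x$, so that $m(x+1)=m(x)+1$. Its initial additive constant is independent and uniform on $[0,1)$. A ring on $b$ resamples the height on $b$ uniformly in the interval $I_b$ between the two neighbouring heights. Under $\PP$, the height function modulo $1$ is reversible.

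\step{1. A Pathwise Entropy Inequality.} Under $\QQ$, the rings have a predictable intensity $N^2\lambda_b(t,p)$. Define a measure on $[0,T]$ by
\[
N\sum_b\int_0^1(\lambda_b\log\lambda_b-\lambda_b+1)\,dp\,dt,
\]
and add to it the corresponding measure for the reversed process. Call the sum $\Lambda$. Then $\E\Lambda[0,T]\le2c+o(1)$.

Let $f_b(m,m')$ be a function of the heights before and after a ring, invariant under a common integer shift, with $|f_b|\le C_fs_b/N$. We claim that
\begin{equation}\label{path}
\frac1N\sum_{\text{rings in }(s,t]}f_b\le\Lambda[s,t]+N\int_s^t\sum_b\Eb(e^{f_b}-1)\,dr+o(1),
\end{equation}
uniformly in $s<t$, in probability. Indeed, $f\lambda\le(\lambda\log\lambda-\lambda+1)+e^f-1$. The martingale error has variance $O(1/N)$, by \eqref{L2} and the bound $\lambda\le C+\lambda\log\lambda-\lambda+1$. By reversibility, \eqref{path} also holds with the two arguments of $f_b$ exchanged on the left. Adding both versions for the function \eqref{fV}, and using Lemma~\ref{hardy}, gives
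\begin{equation}\label{path2}
\int_s^t\cH_\ell\,dr\le C\Lambda[s,t]+C_\ell(t-s)+o(1),
\end{equation}
with $C$ independent of $\ell$.

\step{2. Test Functionals.} For a continuous function $\psi(x,v)$ which is $1$-periodic in both variables, and a nondecreasing $m$, put
\begin{align*}
G_\psi(m)&=\int_0^1\!\int_0^{m(x)}\psi(x,v)\,dv\,dx,\\
|\psi|_m&=\sup_x\ \sup_{m(x-)\le v\le m(x+)}|\psi(x,v)|\min\big(v-m(x-),\,m(x+)-v\big).
\end{align*}
Suppose that $|\psi|_{m^0}<1$. We claim that, for some $\ell$ and some $L^1$-neighbourhood of $m^0$,
\begin{equation}\label{local}
|G_\psi(m_t)-G_\psi(m_s)|\le C\Lambda[s,t]+C_\ell(t-s)+o(1)
\end{equation}
whenever the path stays in that neighbourhood during $[s,t]$. Here $C$ does not depend on $\psi$ or $m^0$.

Put $a_b^\pm=A_b^\pm/\en_N-|I_b|$, which is nonnegative for large $N$. For small $\ell$, large $N$ and $m$ near $m^0$, we have
\begin{equation}\label{psi}
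|\psi(x,v)|\le\frac1{a_b^-+p|I_b|}+\frac1{a_b^++(1-p)|I_b|}
\end{equation}
for all $x$ in the bond $b$ and all $v=\inf I_b+p|I_b|\in I_b$. Otherwise, take a violating sequence with $\ell\to0$, $N\ell^2\to\infty$ and $m\to m^0$, along which $(x,v)$ converges. For each fixed $r>0$, the first denominator is at most $v-m(x-r)+o(1)$, and the second is at most $m(x+r)-v+o(1)$. In the limit this contradicts $|\psi|_{m^0}<1$.

A ring which moves the height on $b$ from $v$ to $v'$ changes $NG_\psi$ by $\Psi_b(v')-\Psi_b(v)$. Here $\Psi_b$ is the primitive, with mean zero on $I_b$, of the average of $\psi(\cdot,v)$ over $b$. Put $r_b^\pm=s_b/(NA_b^\pm)\le1$. Integrating \eqref{psi} and using $1-r+rp\ge p^r$, we find
\[
|\Psi_b(v)|\le C(r_b^-+r_b^+)\log\frac1{p(1-p)}.
\]
So $N\sum_b\Eb(e^{\pm\theta\Psi_b}-1)\le C\cH_\ell$ for a small absolute constant $\theta$. Apply \eqref{path} to $\pm\theta\Psi_b(v')$, and its reversed version to $\mp\theta\Psi_b(v)$. Adding them and using \eqref{path2} proves \eqref{local}.

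If $\|\psi\|_\infty\le1$, then $|\Psi_b|\le|I_b|$. In that case the same argument gives \eqref{local} with $\ell=1$ and no restriction on the path.

\step{3. Reparametrisation.} Take any events whose $\QQ$-probability is bounded below along a subsequence. Within them, select realisations for which $\Lambda[0,T]$ is bounded and the errors above vanish, for all $\ell\in\{1/n\}$ and a countable dense set of $\psi$.

Reparametrise by $\sigma=t+\Lambda[0,t]$. By the unrestricted form of \eqref{local} and the Arzel\`a--Ascoli theorem, a subsequence converges uniformly to a continuous curve $(t(\sigma),m(\sigma))$, with heights in the $L^1$ topology. The function $t(\sigma)$ is Lipschitz, and $G_\psi(m(\sigma))$ is $C\|\psi\|_\infty$-Lipschitz.

Fix $\sigma$ with $t'(\sigma)=0$, and write $m=m(\sigma)$. By \eqref{local}, homogeneity and density, the seminorm
\[
D(\psi)=\limsup_{\sigma'\to\sigma}\frac{|G_\psi(m(\sigma'))-G_\psi(m)|}{|\sigma'-\sigma|}
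\]
satisfies $D(\psi)\le C|\psi|_m$ for every $\psi$.

\step{4. Atoms Do Not Move.} Let $\chi=\chi(v)\ge0$ be compactly supported, modulo $1$, in a jump interval $(m(x-),m(x+))$. Since $\int_0dv/v=\infty$, we can find $\chi_\pm\ge0$ with the same integral as $\chi$ and with $|\chi_\pm|_m$ arbitrarily small. They are supported in the same interval, respectively to the right and to the left of the support of $\chi$.

Let $X$ and $X'$ be the inverses of $m$ and $m(\sigma')$. Then
\[
G_\chi(m(\sigma'))-G_\chi(m)=-\int\chi(v)(X'-X)(v)\,dv,
\]
where the integral is over one period. On the jump interval $X$ is constant, so $X'-X$ is nondecreasing there. The increment of $G_\chi$ thus lies between those of $G_{\chi_-}$ and $G_{\chi_+}$. Hence $D(\chi)=0$.

Now let $\varphi=\varphi(x)$ be continuous. For each of the finitely many jumps $x_j$ of $m$ larger than $2\eps$, take such a function $\chi_j\le1$, equal to $1$ except within $\eps$ of the ends of the jump interval. Then $|\varphi-\sum_j\varphi(x_j)\chi_j|_m\le\eps\|\varphi\|_\infty$. It follows that $D(\varphi)=0$.

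So the Lipschitz function $G_\varphi(m(\sigma))$ has zero derivative wherever $t'(\sigma)=0$. Since $t'=0$ almost everywhere on the preimage of any null set, it is an absolutely continuous function of $t$. Taking $\varphi=-F'$ gives the required regularity of $\xi^*_t=\en\,\partial_xm$. This path represents $\Xi$, so it does not depend on the selection. As the events in Step~3 were arbitrary, uniform convergence in probability follows.
\end{proof}

\subsection{The Upper Bound}
Shrinking $\Omega_N$, we may assume that the convergence in Proposition~\ref{AC} is uniform on $\Omega_N$. For $\beta\in(0,1)$, let $O_\beta\subset(0,T)$ be the set of times at which $\xi_t^*$ has no atom of mass at least $\beta$. It is open and has full measure. On a compact subset of $O_\beta$, all sufficiently short intervals have empirical mass at most $2\beta$ for large $N$. Put
\[
j_b=\Eb J_b^2=\tfrac13\big(\xi(x)^2+\xi(y)^2-\xi(x)\xi(y)\big).
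\]

\begin{lemma}\label{repl}
For $f\in C_c^\infty(O_\beta\times\TT)$ with $|f|\le1$,
\[
\limsup_N\Big|\E\int\ip{f,j}\,dt-\iint fu^2\Big|\le C\beta,
\]
where $C$ does not depend on $f$ or $\beta$.
\end{lemma}
\begin{proof}
The function $U_b=\xi(x)\xi(y)-s_b^2/6=\frac12(\xi(x)^2+\xi(y)^2)-2j_b$ has $\Eb U_b=0$. Apply Lemma~\ref{FK} to a small multiple of $\pm\beta^{-1}N^{-2}fU_b1(s_b\le2\beta N)$, and use \eqref{L2}. This gives
\begin{equation}\label{first}
\Big|\E\int\ip{f,\xi^2-2j}\,dt\Big|\le C\beta+o(1).
\end{equation}

Take a small $\ell$ and a lattice distance $r\in[\ell,2\ell]$. Let $M_b$ be the empirical mass between the bonds $b$ and $b+r$, and put $F=\ip{f,M^2}$. A ring on $b$ changes $NF$ by at most $C\beta s_b/N$. Let $\mathcal L$ be the KMP generator. Applying \eqref{mart} to the increments of $\pm\beta^{-1}NF$, and using \eqref{L2}, gives $|\E\int(\partial_t+\mathcal L)F\,dt|\le C\beta$.

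With $\Delta_N$ the rescaled lattice Laplacian,
\[
\mathcal L(M_b^2)=\tfrac12\Delta_N(M^2)_b-\tfrac12\sum_{v\in b}\big(\xi(v+r)-\xi(v)\big)^2+j_b+j_{b+r}.
\]
Since $\ip{1,M^2}\le C\ell$, it follows that
\[
\Big|\E\int\ip{f,\xi^2-j-\xi\,\xi(\cdot+r)}\,dt\Big|\le C\beta+C_f\ell .
\]
Average over $r$, and let $N\to\infty$ and then $\ell\to0$. The term $\xi\,\xi(\cdot+r)$ contributes $\iint fu^2$, because $u\in L^2_{t,x}$. Subtracting \eqref{first} proves the lemma.
\end{proof}

\begin{proof}[Proof of the upper bound for $d=1$]
For smooth $H$, write
\[
\mathcal K(H)=\int H_T\,d\xi_T^*-\int H_0\,d\xi_0^*-\iint\big(\partial_tH+\tfrac12\partial_x^2H\big)u .
\]
Suppose first that $H$ is compactly supported in $O_\beta\times\TT$. Apply \eqref{mart} to the increments $J_b\nabla_bH$ of $N\ip{H,\xi}$, which are $O(\beta)$ on $\Omega_N$. Multiply $e^Y$ by the mean-one variable $\prod_x\rho\phi(x)e^{(1/\rho-\phi(x))\xi_0(x)}$, where $\phi>0$ is continuous. Use Lemma~\ref{repl} for the second-order term of the compensator, and optimise over $\phi$. We obtain
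\begin{equation}\label{final}
c\ge S_\rho(\xi_0^*)+\mathcal K(H)-\tfrac12\|u\,\partial_xH\|^2-C\beta,
\end{equation}
where $C$ depends on $H$ only through an upper bound for $\|\partial_xH\|_\infty$.

Now let $H$ be any finite sum of products of smooth functions of $t$ and of $x$. Take smooth cutoffs $\chi_n(t)\uparrow1_{O_\beta}$. By the absolute continuity in Proposition~\ref{AC}, $\mathcal K(\chi_nH)\to\mathcal K(H)$. So \eqref{final} holds for $H$. Let $\beta\to0$, and extend to all smooth $H$ by density. The Riesz theorem gives $g$ such that $\mathcal K(H)=\iint ug\,\partial_xH$ for all $H$, and $\frac12\|g\|^2\le c-S_\rho(\xi_0^*)$. Thus $I(\Xi)\le c$.
\end{proof}

\subsection{The Lower Bound}
Let $\xi$, $u$ and $g$ be as in \eqref{I1}, with finite cost. By Lemma~\ref{drift}, $I^-\le\mathcal I_\rho$ on smooth positive paths. It therefore suffices to approximate $\Xi$ by such paths without increasing the limiting cost.

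\step{1. Mollification in Space.} Let $\iota_r$ be the periodisation of the probability density proportional to $\operatorname{sech}(x/r)$, so that $|\iota_r'|\le\iota_r/r$. Then $u^r=\xi*\iota_r$ solves the skeleton equation with drift $g^r=((ug)*\iota_r)/u^r$. By Jensen's inequality, $S_\rho(u_0^r)\le S_\rho(\xi_0)$. Put
\[
\mathcal D(t)=\|\partial_xw_t\|_{L^2_x}^2,\qquad B_r=\{t:\mathcal D(t)>1/r\}.
\]

For $t\notin B_r$, we have $|w_t(x)-w_t(y)|\le\sqrt{|x-y|/r}$. Hence
\[
|g_t^r(x)|\le C\int|g_t(y)|e^{\sqrt{|x-y|/r}}\iota_r(x-y)\,dy,
\]
and so $\|g_t^r\|_{L^2_x}\le C\|g_t\|_{L^2_x}$. For almost every $t$, $u_t$ is continuous and positive, so $g_t^r\to g_t$ in $L^2_x$. By dominated convergence, $g^r1_{B_r^c}\to g$ in $L^2_{t,x}$.

For $t\in B_r$, consider $F=u_t\,\iota_r(x-\cdot)$. It satisfies
\[
\|F\|_\infty\le\|F\|_1+\|F'\|_1\le(1+r^{-1})\|F\|_1+\big(\mathcal D(t)\|F\|_\infty\|F\|_1\big)^{1/2}.
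\]
Thus $\|F\|_\infty\le C\mathcal D(t)\|F\|_1$. Since $|g^r_t(x)|\le\|g_t\|_{L^2_x}\|F\|_2/\|F\|_1$, this gives $\|g_t^r\|_\infty\le C\mathcal D(t)^{1/2}\|g_t\|_{L^2_x}$. The right side is integrable in time and $|B_r|\to0$. So $g^r1_{B_r}\to0$ in $L^1_tL^\infty_x$.

Both parts of $g^r$ belong to $L^1_tC^j_x$ for every $j$. Solutions of \eqref{sk} depend continuously on the drift in $L^1_tC^1_x$, so we may also mollify these parts in time. We obtain smooth positive solutions $u^n\to\Xi$, with $S_\rho(u_0^n)\le S_\rho(\xi_0)$ and with smooth drifts $g^n+k^n$, where
\[
g^n\to g\ \text{ in }L^2_{t,x},\qquad k^n\to0\ \text{ in }L^1_tL^\infty_x .
\]

\step{2. Removal of $k^n$.} Choose a smooth function $\sigma=\sigma_n(t)$ with $\sigma(0)=0$, $\sigma'\ge\|k_t^n\|_\infty$ and $\sigma_n(T)\to0$. Let $m$ be a primitive of $u^n$ which solves $\partial_tm=\frac12\partial_x^2m-(g^n+k^n)\partial_xm$. Put
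\[
m^\pm(t,x)=m(t,x\pm\sigma(t))\pm1/n,\qquad g^\pm(t,x)=g^n(t,x\pm\sigma(t)).
\]
Since $\partial_xm>0$, the function $m^+$ is a supersolution for the drift $g^+$, and $m^-$ is a subsolution for the drift $g^-$. Both $g^+$ and $g^-$ converge to $g$ in $L^2_{t,x}$.

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Set
\[
\mathsf b(t,x,v)=g^-+(g^+-g^-)\,\chi\Big(\frac{v-m^-}{m^+-m^-}\Big).
\]
Consider the problem
\[
\partial_t\tilde m=\tfrac12\partial_x^2\tilde m-\mathsf b(t,x,\tilde m)\partial_x\tilde m,\qquad\tilde m_0=m_0,\qquad\tilde m(x+1)=\tilde m(x)+\en.
\]
It is semilinear, with smooth bounded coefficients and linear growth in the gradient, so it has a global smooth solution \cite{LSU}. By comparison, $m^-\le\tilde m\le m^+$.

The function $\tilde u=\partial_x\tilde m$ solves \eqref{sk} with the smooth drift $\tilde g=\mathsf b(t,x,\tilde m)$, and it is positive by the maximum principle. Since $\tilde g$ lies between $g^-$ and $g^+$, it converges to $g$ in $L^2_{t,x}$. Finally,
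\[
\|\tilde m_t-m_t\|_{L^1_x}\le2\en\sigma_n(T)+2/n,
\]
so $\tilde u\to\Xi$. Hence $I^-(\Xi)\le S_\rho(\xi_0)+\frac12\|g\|^2$. This completes the proof of Theorem~\ref{main}.\qed

\end{document}
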